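\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\hdR}{\widehat{\mathrm{dR}}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\conj}{\operatorname{Fil}^{\mathrm{conj}}}
\newcommand{\pdim}{\operatorname{\mathit p-dim}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
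\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title{Bass' question and a one-variable Vorst theorem\\ in finite characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a singular affine variety of dimension $d$ over a perfect field of finite characteristic has non-zero Nil group $NK_n$ in every degree $n>d$, and we establish the corresponding result for excellent $\F$-algebras. This answers a question of Bass affirmatively above the dimension, and it shows that one variable and one degree suffice in Vorst's conjecture for such varieties. For curves we answer Bass' question in all degrees.
\end{abstract}

\section*{Introduction}
We will prove that if $A$ is a singular, $d$-dimensional algebra of finite type over a perfect field of characteristic $p>0$, then the split injection
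\[K_n(A)\longrightarrow K_n(A[t])\]
fails to be surjective in \emph{every} degree $n>d$. Its cokernel is the Nil group $NK_n(A)$, which is zero in all degrees when $A$ is regular. Thus any one of the groups $NK_n(A)$, for $n>d$, decides whether $A$ is regular.

This statement bears on two problems from the 1970s, whose history we recall first. A ring $A$ is called $K_n$-regular if $K_n(A)=K_n(A[t_1,\dots,t_r])$ for all $r$. H.~Bass \cite{Bass} asked whether the first variable controls the second:
\begin{quote}
Does $K_n(A)=K_n(A[t])$ imply $K_n(A)=K_n(A[t_1,t_2])$?
\end{quote}
G.~Corti\~nas, C.~Haesemeyer, M.~Walker and C.~Weibel showed that the answer is yes for algebras essentially of finite type over a field of infinite transcendence degree over $\Q$ \cite{CHWW1} (see also J.~Gubeladze \cite{Gubeladze}), and that it is no for $K_0$ of a normal surface over a number field \cite{CHWW2}. Their work rests on a formula for $NK_n$ in terms of Hochschild homology which holds only for $\Q$-algebras. We know of no earlier general affirmative result in finite characteristic.

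The second problem is T.~Vorst's conjecture \cite{Vorst} that a $K_{d+1}$-regular, $d$-dimensional algebra, essentially of finite type over a field, is regular. It was proved in characteristic zero by Corti\~nas, Haesemeyer and Weibel \cite{CHW}. For algebras of finite type over a perfect field of characteristic $p$ it was proved by T.~Geisser and L.~Hesselholt \cite{GH} assuming resolution of singularities, and unconditionally by M.~Kerz, F.~Strunk and G.~Tamme \cite{KST}. The latter treat all excellent $\F$-algebras, with the dimension replaced by
\[\pdim A:=\sup_{\fp\in\Spec A}\big(\rk_pk(\fp)+\hgt\fp\big),\qquad\text{where }\rk_pF:=\log_p[F:F^p];\]
this equals $\dim A$ if $A$ is of finite type over a perfect field. The bound $d+1$ has recently been lowered for special singularities, such as local complete intersections in characteristic zero \cite{Shen} and toric varieties \cite{HHW}. All these theorems assume $K_n$-regularity, which involves arbitrarily many variables and forces the vanishing of the Nil groups in every degree $\le n$. Our main result, proved in section \ref{subsection_main}, reaches the conclusion of \cite[Thm.~A]{KST} from the vanishing of a single group:

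\begin{theorem}\label{theorem_main}
Let $A$ be an excellent Noetherian $\F$-algebra, and let $n>\pdim A$ be an integer. If $NK_n(A)=0$, then $A$ is regular.
\end{theorem}

Since regular rings are $K_n$-regular, this settles Bass' question in the same range:

\begin{corollary}
Let $A$ and $n$ be as in theorem \ref{theorem_main}. If $K_n(A)=K_n(A[t])$, then $K_n(A)=K_n(A[t_1,\dots,t_r])$ for all $r$.
\end{corollary}

We do not address the degrees $n\le\pdim A$ in general. For curves, however, they are accessible by excision, and in section \ref{section_curves} we obtain a complete answer:

\begin{theorem}\label{theorem_curves}
Let $A$ be an algebra of finite type and of dimension $\le1$ over a perfect field of characteristic $p$, and let $n\in\Z$. If $NK_n(A)=0$, then $A$ is $K_n$-regular.
\end{theorem}

Both theorems are false in characteristic zero. Indeed, Y.~Gao's recent counterexample to Berger's conjecture \cite{Gao} is a singular curve over $\Q$ with $NK_2=0$; see example \ref{example_char_zero}.

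The main new ingredient is the following lifting theorem, proved in section \ref{subsection_high}. It concerns the syntomic complexes $\Z_p(i)$ of B.~Bhatt, M.~Morrow and P.~Scholze \cite{BMS}, and the derived exterior powers $L\Omega^i$ of the cotangent complex.

\begin{theorem}\label{theorem_syntomic}
Let $S$ be a domain which is a filtered colimit of smooth $\F$-algebras, and suppose that $\Omega^1_S$ is free of finite rank $m$. Let $f\in S$ be neither zero nor a unit, and put $C=S/(f)$. Then the canonical map
\[H^m(\Z_p(i)(C))\longrightarrow H^m(L\Omega^i_C[-i])\]
is surjective for all $i>m$.
\end{theorem}

Let us now outline the proof of theorem \ref{theorem_main}. We may localise to an isolated singularity $R$, and embed it minimally in a regular local ring whose module of differentials has rank $m$. The Hochschild homology of $R$ contains non-zero classes in the degrees $j\le m$, given by differential forms, and in the degrees $j=m+2,m+4,\dots$, given by the top form times divided powers of a defining equation. These are the classes behind the smoothness criterion of L.~Avramov and M.~Vigu\'e-Poirrier \cite{AVP}. There are two difficulties: they must be lifted to $K$-theory, and in large degrees they occupy only one parity.

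We deal with both by working over the perfect ring $B=\F[t^{1/p^\infty}]$, in which $dt=0$. If $\omega$ is one of these classes, of degree $j>\pdim R$, then we lift $\omega\otimes t$ to the $p$-adic $K$-theory of $R\otimes B$. For $j\le m$ we use a Steinberg symbol and the Geisser--Levine theorem; the idea of playing a symbol against a vanishing theorem above the dimension is taken from \cite{GH}. For $j>m$ we use theorem \ref{theorem_syntomic}. A finite exponent theorem of Morrow \cite[App.~A]{CPT} then turns the lift into a non-zero element of $NK_j(R)$. Because this element is detected by a class which does not involve $dt$, its product with the symbol $\{t\}$ is detected as well, and that gives $NK_{j+1}(R)\neq0$.

\subsection*{Notation and conventions}
Rings are commutative and unital, and $p$ is a prime number. We write $K$ for non-connective $K$-theory, and regard $NK_n(A)$ as the kernel of the map $K_n(A[t])\to K_n(A)$ given by $t\mapsto0$. The $p$-completion of a theory $E$ is denoted $E(-;\Z_p)$.

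Unless another base is shown, tensor products, differential forms, cotangent complexes $L$ and Hochschild homology $HH$ are taken over $\F$. Complexes are indexed so that $H^a=\pi_{-a}$, and $D^{\le m}$ denotes those having no cohomology in degrees $>m$. Throughout, $B:=\F[t^{1/p^\infty}]$ and $A_B:=A\otimes B$. As $B$ is perfect, $L_B=0$ and $HH(B)=B$. We freely use Popescu's theorem that a regular Noetherian $\F$-algebra is a filtered colimit of smooth ones.

\section{Detecting Nil classes at a singular point}\label{section_detecting}
This section fixes the local setting and proves proposition \ref{proposition_criterion}, which is the criterion by which we will recognise non-zero Nil groups.

Let $R$ be a Noetherian local $\F$-algebra which is $F$-finite (i.e., finite over its subring of $p$-th powers) and is not regular. Let $\fm$ be its maximal ideal and $\kappa$ its residue field. By O.~Gabber \cite[Rem.~13.6]{Gabber}, $R$ is a quotient of an $F$-finite regular ring. After localising that ring and dividing by part of a regular system of parameters, we obtain
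\[R=S/I,\qquad 0\neq I\subseteq\fn^2,\]
where $(S,\fn)$ is an $F$-finite regular local ring. Choose $f\in I\setminus\fn I$ and put $Z:=S/(f)$.

Let $z_1,\dots,z_e$ be a regular system of parameters of $S$, so $e\ge1$, and let $z_{e+1},\dots,z_m\in S$ lift a $p$-basis of $\kappa$. For any prime $\fp$ of any $\F$-algebra $A$ there is an exact sequence
\begin{equation}\label{eq_conormal}
0\to\fp A_\fp/\fp^2A_\fp\to\Omega^1_A\otimes_Ak(\fp)\to\Omega^1_{k(\fp)}\to0.
\end{equation}
The module $L_S=\Omega^1_S$ is flat and finitely generated, so it is free with basis $dz_1,\dots,dz_m$. It also follows from (\ref{eq_conormal}) that $\rk_pk(\fp)+\hgt\fp=m$ for every prime $\fp$ of $S$. Since $S$ is a domain and $I\ne0$, heights drop on passing to $R$, and so
\begin{equation}\label{eq_pdim}
\pdim R<m.
\end{equation}

For $C=Z$ or $R$ we define
\[T(C):=HH(C)\otimes^L_C\kappa,\qquad T_j(C):=\pi_jT(C).\]
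The Hochschild--Kostant--Rosenberg (HKR) filtration of $HH(C)$ induces a descending filtration $\Fil^iT(C)$, $i\ge0$, in which $\Fil^i$ is $i$-connective and $\gr^i=(L\Omega^i_C\otimes^L_C\kappa)[i]$. The next lemma is a version, for possibly imperfect $\kappa$, of the calculation underlying \cite{AVP}.

\begin{lemma}\label{lemma_hochschild}
\begin{enumerate}
\item[(i)] The map $T_*(Z)\to T_*(R)$ is injective.
\item[(ii)] For $1\le j\le m$, the product $dz_1\cdots dz_j\in T_j(R)$ is non-zero.
\item[(iii)] Let $i\ge m$ and $j=2i-m$. Then $\pi_j\Fil^iT(Z)$ injects into $T_j(Z)$, and it maps isomorphically to $\pi_j\gr^iT(Z)=H^m(L\Omega^i_Z[-i]\otimes^L_Z\kappa)$, which is one-dimensional over $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first rewrite $T_*$ as a Tor algebra. The map $\F[z_1,\dots,z_m]\to S$ has zero cotangent complex, hence is formally \'etale. So $S\to\kappa$ lifts to a local homomorphism
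\[S\longrightarrow S^\sharp:=\kappa[[y_1,\dots,y_m]],\qquad z_a\mapsto\overline z_a+y_a.\]
It carries $z_1,\dots,z_e$ to the regular sequence $y_1,\dots,y_e$, and is therefore flat. Put $C^\sharp=C\otimes_SS^\sharp$ for $C=S,Z,R$. The map
\[L_C\otimes^L_C\kappa\longrightarrow L_{C^\sharp/\kappa}\otimes^L_{C^\sharp}\kappa\]
is an equivalence for $C=S$, since it takes the basis $dz_a$ to the basis $dy_a$. By the transitivity triangles and flat base change for $L_{C/S}$, it is also an equivalence for $C=Z,R$. Comparing HKR filtrations, we deduce that the natural multiplicative map
\[T(C)\longrightarrow HH(C^\sharp/\kappa)\otimes^L_{C^\sharp}\kappa=\kappa\otimes^L_{C^\sharp}\kappa\]
is an equivalence for $C=Z,R$.

The ideal $IS^\sharp$ lies in the square of the maximal ideal of $S^\sharp$, and by flatness $f$ belongs to a minimal generating set of it. We now use the theorem of Gulliksen and Schoeller \cite[Thm.~6.3.5]{Avramov} that Tate's acyclic closure is a minimal resolution of the residue field. Over $R^\sharp$ this resolution is built from the Koszul complex on $y_1,\dots,y_m$, with exterior variables $v_1,\dots,v_m$, by adjoining one divided power variable of degree $2$ for each minimal generator of $IS^\sharp$, and then variables of degrees $\ge3$. Let $w$ be the variable attached to $f$. Over the hypersurface $Z^\sharp$ the resolution has only the variables $v_1,\dots,v_m,w$. By minimality,
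\begin{equation}\label{eq_tate}
T_*(Z)=\textstyle\bigwedge_\kappa(v_1,\dots,v_m)\otimes_\kappa\Gamma_\kappa(w),
\end{equation}
and $T_*(Z)\to T_*(R)$ is the inclusion of the subalgebra on these variables. This proves (i). It also proves (ii), because $dz_1,\dots,dz_m$ is a basis of $T_1$.

Finally, $f\in\fn^2$ implies that $L_Z\otimes^L_Z\kappa\simeq\kappa^m\oplus\kappa[1]$, whence
\[\gr^iT(Z)\simeq\bigoplus_{a+k=i}\textstyle\bigwedge^a(\kappa^m)\otimes_\kappa\Gamma^k(\kappa)\,[a+2k].\]
In each degree the sum over $i$ of these spaces has the same finite dimension as (\ref{eq_tate}). So the spectral sequence of the filtration degenerates, i.e., every $\pi_*\Fil^iT(Z)$ injects into $T_*(Z)$. For $i\ge m$ the lowest degree occurring in $\gr^i$ is $2i-m$, and it occurs with dimension one. This gives (iii).
\end{proof}

For any $\F$-algebra $E$, the Dennis trace and the K\"unneth formula give a map
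\[\tau:K(R\otimes E)\longrightarrow HH(R\otimes E)\longrightarrow T(R)\otimes HH(E).\]
It is multiplicative, and it sends the class of a unit $u$ to $du/u$. The first arrow factors through $K(R\otimes E;\Z_p)$ and the cyclotomic trace to $TC(R\otimes E;\Z_p)$. Taking $E=B$ we obtain
\[\tau:K_j(R_B;\Z_p)\longrightarrow T_j(R)\otimes B,\]
and similarly for $Z$. An element of the target will be called \emph{constant} if it lies in $T_j(R)\otimes1$.

To return from $p$-adic to integral $K$-theory we need the following:

\begin{theorem}[Morrow {\cite[App.~A]{CPT}}]\label{theorem_exponent}
Let $A$ be an excellent Noetherian local $\F$-algebra. Then $NK(A;\Z_p)[1/p]=0$. Consequently, each group $NK_a(A)$ is killed by a power of $p$.
\end{theorem}

The first assertion is proved there, for all quasi-excellent Noetherian $\F$-schemes, in preparation for Thm.~A.7; the proof uses $h$-descent and alterations, and it does not assume resolution of singularities. We recall why it implies the second. Since $NK(A)[1/p]=0$ by \cite{Weibel}, the fibre of $NK(A)\to NK(A;\Z_p)$ vanishes after inverting $p$. But $p$ is invertible on this fibre, so it is zero. Hence each $NK_a(A)$ is both derived $p$-complete and $p$-power torsion, and such a group has finite exponent \cite{Bhatt}. The theorem applies to $R$, as $F$-finite Noetherian rings are excellent \cite{Kunz}.

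\begin{proposition}\label{proposition_criterion}
Suppose that there exists $x\in K_j(R_B;\Z_p)$ such that $\tau(x)$ is not constant. Then $NK_j(R)\neq0$ and $NK_{j+1}(R)\neq0$.
\end{proposition}
\begin{proof}
The ring $R_B$ is the union of the polynomial rings $R[t^{1/p^r}]$. So $K(R_B)=K(R)\oplus N$, where $N$ is a sequential colimit of copies of $NK(R)$. By theorem \ref{theorem_exponent} each homotopy group of $N$ is killed by a power of $p$. Thus $N$ is $p$-complete and
\[K_j(R_B;\Z_p)=K_j(R;\Z_p)\oplus\pi_jN.\]
On the first summand $\tau$ takes constant values, so we may assume that $x\in\pi_jN$. Then $x$ comes from an element $x_0\in NK_j(R)\subseteq K_j(R[u])$, where $u=t^{1/p^r}$ for some $r$. In particular $NK_j(R)\ne0$.

Write $\tau(x_0)=\alpha+\beta\,du$, with $\alpha\in T_j(R)[u]$ and $\beta\in T_{j-1}(R)[u]$. Since $du$ vanishes in $HH_1(B)$, the image of $\alpha$ in $T_j(R)\otimes B$ is $\tau(x)$. So $\alpha$ is a non-constant polynomial. The product $x_0\cdot\{u\}\in K_{j+1}(R[u^{\pm1}])$ has trace $\alpha\,du/u$. If $NK_{j+1}(R)$ were zero, then the fundamental theorem of $K$-theory would give
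\[K_{j+1}(R[u^{\pm1}])=K_{j+1}(R)\oplus K_j(R)\cdot\{u\},\]
and all traces would lie in $T_{j+1}(R)\oplus T_j(R)\,du/u$. This contradicts the fact that $\alpha$ is not constant.
\end{proof}

\section{Non-vanishing above the dimension}
We keep the notation of section \ref{section_detecting}. In sections \ref{subsection_low} and \ref{subsection_high}, which can be read in either order, we construct classes satisfying the hypothesis of proposition \ref{proposition_criterion}. They are combined in section \ref{subsection_main}.

\subsection{Low degrees: symbols}\label{subsection_low}
The symbol which we want to use is defined only near the closed fibre of $\Spec R_B\to\Spec R$. We extend it by a Mayer--Vietoris argument.

\begin{proposition}\label{proposition_low}
Assume that $U:=\Spec R\setminus\{\fm\}$ is regular, and let $\pdim R<j\le m$. Then there exists $x\in K_j(R_B;\Z_p)$ such that $\tau(x)$ is not constant.
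\end{proposition}
\begin{proof}
Put $d=\pdim R$ and $g=1+tz_1\in R_B$. As $z_1\in\fm$, the scheme $\Spec R_B$ is covered by the quasi-compact opens $\Spec R_B[1/g]$ and $U_B$. Let $W$ be their intersection. We claim that
\[K_a(W;\Z_p)=0\qquad\text{for }a>d.\]
Any local ring $O$ of $W$ is a filtered colimit of regular local $\F$-algebras, so the Geisser--Levine theorem \cite[Thm.~8.1]{GL} identifies $K_a(O;\Z/p)$ with the subgroup of logarithmic forms in $\Omega^a_O$. But $\Omega^1_W$ is the pullback of $\Omega^1_U$, which is locally free of rank $\le d$ by (\ref{eq_conormal}). Hence $K_a(O;\Z/p)=0$ for $a>d$. The space $W$ is homeomorphic to an open subset of $U\times\mathbb A^1$, so it is Noetherian and finite-dimensional. The Zariski descent spectral sequence therefore gives $K_a(W;\Z/p)=0$ for $a>d$. The same follows with $\Z/p^r$ coefficients by induction, and the claim follows in the limit.

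Thomason's Mayer--Vietoris sequence \cite[Thm.~8.1]{TT} now shows that
\[K_j(R_B;\Z_p)\longrightarrow K_j(R_B[1/g];\Z_p)\]
is surjective. Define units of $R$ by $u_a=1+z_a$ for $a\le e$ and $u_a=z_a$ for $a>e$, and let $x$ be a lift of the symbol $\{g,u_2,\dots,u_j\}$.

Hochschild homology commutes with localisation, and $g$ maps to $1$ in $\kappa\otimes B$. So $\tau$ factors through $K_j(R_B[1/g];\Z_p)$, and $\tau(x)$ can be computed from the symbol. As $dt=0$ we have $dg=t\,dz_1$, whence
\[\tau(x)=(\overline u_2\cdots\overline u_j)^{-1}\,dz_1\cdots dz_j\otimes t.\]
This is not constant, by lemma \ref{lemma_hochschild}(ii).
\end{proof}

\subsection{High degrees: syntomic cohomology of hypersurfaces}\label{subsection_high}
Here we prove theorem \ref{theorem_syntomic} and apply it to $Z_B$. For an $\F$-algebra $C$, let $\dR_C$ be its derived de Rham complex. It has a descending Hodge filtration $F^i$, with graded pieces $L\Omega^i_C[-i]$, and an ascending conjugate filtration $\conj_i$; these are derived from the truncations $\Omega^{\ge i}$ and $\tau^{\le i}\Omega^\bullet$ respectively. We write $\hdR_C$ for the Hodge completion.

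\begin{remark}\label{remark_BMS}
We collect what we need from \cite[Thms.~1.12, 1.17, 6.7, 8.14, 8.17]{BMS}. Let $C$ be a quasisyntomic $\F$-algebra, i.e., one for which $L_C$ has Tor amplitude in $[-1,0]$. Let $\N^i$, for $i\ge0$, be the $i$-th step of the Nygaard filtration on the Nygaard-completed derived crystalline cohomology $\N^0$ of $C$. These are derived $p$-complete complexes, equipped with maps
\[\iota:\N^{i+1}\to\N^i,\qquad\sigma:\N^{i-1}\to\N^i,\qquad\can,\,\varphi_i:\N^i\to\N^0.\]
Here $\iota$ and $\can$ are the structure maps of the filtration, $\sigma$ is multiplication by $p$, and $\varphi_i$ is the divided Frobenius; we put $\N^{-1}:=\N^0$. They have the following properties.
\begin{enumerate}
\item[(a)] For $i\ge1$ one has $\varphi_i\sigma=\varphi_{i-1}$, \ $\can\,\sigma=p\,\can$, \ $\varphi_i\iota=p\,\varphi_{i+1}$, and $\can\,\iota=\can$.
\item[(b)] The cofibre of $\sigma:\N^{i-1}\to\N^i$ is $F^i\hdR_C$, compatibly with the maps $\iota$. In particular, $\N^0/p=\hdR_C$.
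\item[(c)] The composition of $\varphi_i$ with $\N^0\to\N^0/p$ factors as
\[\N^i\longrightarrow\N^i/\N^{i+1}\xrightarrow{\ \simeq\ }\conj_i\dR_C\longrightarrow\hdR_C.\]
\item[(d)] $TC(C;\Z_p)$ has a complete descending filtration with $\gr^i=\Z_p(i)(C)[2i]$, where $\Z_p(i)(C)$ is the fibre of $\varphi_i-\can:\N^i\to\N^0$.
\item[(e)] The map $TC(C;\Z_p)\to HH(C)$ takes this filtration to the HKR filtration. On $\gr^i[-2i]$ it induces the composition of $\Z_p(i)(C)\to\N^i$ with
\[\rho:\N^i\longrightarrow F^i\hdR_C\longrightarrow L\Omega^i_C[-i].\]
\end{enumerate}
The composition in (e) is the canonical map of theorem \ref{theorem_syntomic}. Some of these statements appear in \cite{BMS} for quasiregular semiperfect rings, where all the complexes are discrete, and they pass to $C$ by quasisyntomic descent.
\end{remark}

Until the end of the proof of theorem \ref{theorem_syntomic}, the letters $S$, $f$, $m$ and $C$ are as in its statement. Then $L_C$ is the complex $C\xrightarrow{df}\Omega^1_S\otimes_SC$, so $C$ is quasisyntomic. Moreover $L\Omega^i_C[-i]$ has a finite filtration with graded pieces $\Omega^a_S\otimes_S\Gamma_C^{i-a}(C)[-a]$, for $0\le a\le\min(i,m)$. Hence
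\begin{equation}\label{eq_bound}
L\Omega^i_C[-i]\in D^{\le m}\qquad\text{for all }i.
\end{equation}
The following lemma compares the two filtrations of $\dR_C$ in this top degree. It will be important that the conjugate index is $i-1$ rather than $i$.

\begin{lemma}\label{lemma_conjugate}
If $i>m$, then the map $H^m(\conj_{i-1}\dR_C)\to H^m(\dR_C/F^{i+1})$ is surjective.
\end{lemma}
\begin{proof}
Write $i=m+k$, so $k\ge1$. We begin with the universal equation. Let $Q_\bullet$ be the bar resolution of $\F=\F[y]/(y)$ over $\F[y]$. Thus $Q_n=\F[y,y_1,\dots,y_n]$, and $Q_\bullet$ is graded by giving all variables weight one. Let $\mathcal D$ be the geometric realisation of the simplicial complex $\Omega^\bullet_{Q_\bullet/\F[y]}$, with its Hodge and conjugate filtrations defined termwise. Then:
\begin{itemize}
\item $\gr^r_F\mathcal D\simeq\Gamma^r\big((y)/(y^2)\big)$ is concentrated in degree $0$ and weight $r$. So $\mathcal D/F^r$ is concentrated in degree $0$ and in weights $<r$.
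\item $F^{k+1}\mathcal D$ is concentrated in weights $\ge k+1$, since this is so termwise.
\item $\mathcal D/\conj_{k-1}$ is concentrated in weights $\ge kp$. Indeed, by the Cartier isomorphism, $H^a(\Omega^\bullet_{Q_n/\F[y]})$ is concentrated in weights $\ge ap$.
\end{itemize}
Since $kp>k$, the map $\conj_{k-1}\mathcal D\to\mathcal D/F^{k+1}$ is an equivalence in weights $\le k$, and its target has no other weights. Therefore
\begin{equation}\label{eq_universal}
H^0(\conj_{k-1}\mathcal D)\longrightarrow H^0(\mathcal D/F^{k+1})\quad\text{is surjective.}
\end{equation}

A non-zero element of the domain $S$ which is algebraic over $\F$ is a unit. So $f$ is transcendental, and the map $\F[y]\to S$, $y\mapsto f$, is flat. Hence $P_\bullet:=S\otimes_{\F[y]}Q_\bullet$ is a resolution of $C$ by filtered colimits of smooth $\F$-algebras. It follows that $\dR_C$, with both its filtrations, is the realisation of $\Omega^\bullet_{P_\bullet}$.

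Filter $\Omega^\bullet_{P_n}$ by the subcomplexes $G^a=\Omega^a_S\wedge\Omega^{\bullet-a}_{P_n}$. This is compatible with the simplicial structure, $G^{m+1}=0$, and
\[G^a/G^{a+1}=\Omega^a_S\otimes_{\F[y]}\Omega^\bullet_{Q_n/\F[y]}[-a].\]
The induced filtration of $\dR_C/F^{i+1}$ has $a$-th graded piece $\Omega^a_S\otimes_{\F[y]}(\mathcal D/F^{i+1-a})[-a]$, which is concentrated in degree $a$. So $H^m(\dR_C/F^{i+1})$ is generated by the contribution of $G^m$, namely by the image of
\[\Omega^m_S\otimes_{\F[y]}H^0(\mathcal D/F^{k+1}).\]
By (\ref{eq_universal}) it is even generated by the image of $\Omega^m_S\otimes_{\F[y]}H^0(\conj_{k-1}\mathcal D)$. Finally, the inclusion $G^m\subseteq\Omega^\bullet_{P_n}$ carries
\[\Omega^m_S\otimes_{\F[y]}\big(\tau^{\le k-1}\Omega^\bullet_{Q_n/\F[y]}\big)[-m]\]
into $\tau^{\le m+k-1}\Omega^\bullet_{P_n}$. So these generators come from $H^m(\conj_{i-1}\dR_C)$.
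\end{proof}

\begin{proof}[Proof of theorem \ref{theorem_syntomic}]
We refer to the parts of remark \ref{remark_BMS} by their letters. By (\ref{eq_bound}), the complexes $F^a\dR_C/F^r$ lie in $D^{\le m}$, and their transition maps in $r$ are surjective on $H^m$. So $F^a\hdR_C\in D^{\le m}$ for all $a$. By (b) and derived $p$-completeness we get $\N^0\in D^{\le m}$, and then $\N^a\in D^{\le m}$ for all $a$ by (b) and induction. Consequently $\rho$ and the maps
\[\N^a\longrightarrow F^a\hdR_C,\qquad\N^a\longrightarrow\conj_a\dR_C\]
are surjective on $H^m$, since their fibres lie in $D^{\le m}$.

Put $\theta=\varphi_i-\can$. We claim that
\[\psi:H^m(\N^{i-1})\oplus H^m(\N^{i+1})\longrightarrow H^m(\N^0),\qquad(b,c)\mapsto\theta(\sigma b+\iota c)\]
is surjective. Its cokernel is a derived $p$-complete group, so it is enough to check this after projecting to $H^m(\N^0)/p=H^m(\hdR_C)$. By (a),
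\[\psi(b,c)\equiv\varphi_{i-1}(b)-\can(c)\pmod p.\]
By (b), the elements $\can(c)$ fill out the image of $H^m(F^{i+1}\hdR_C)$, and the quotient by this image is $H^m(\dR_C/F^{i+1})$. By (c), the elements $\varphi_{i-1}(b)$ fill out the image of $H^m(\conj_{i-1}\dR_C)$. So the claim follows from lemma \ref{lemma_conjugate}.

Now let $\omega\in H^m(L\Omega^i_C[-i])$, and choose $\nu\in H^m(\N^i)$ with $\rho(\nu)=\omega$. By the claim there exist $b,c$ such that $\nu':=\nu-\sigma b-\iota c$ is killed by $\theta$. Hence $\nu'$ comes from $H^m(\Z_p(i)(C))$. Since $\rho\sigma=0$ and $\rho\iota=0$, we still have $\rho(\nu')=\omega$.
\end{proof}

We return to the notation of section \ref{section_detecting}. The next proposition does not require the singularity to be isolated.

\begin{proposition}\label{proposition_high}
Let $j=m+2k$ with $k\ge1$. Then there exists $x\in K_j(R_B;\Z_p)$ such that $\tau(x)$ is not constant.
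\end{proposition}
\begin{proof}
Put $i=m+k$, so that $j=2i-m$. The ring $S_B$ and the element $f$ satisfy the hypotheses of theorem \ref{theorem_syntomic} with the same $m$, because $\Omega^1_B=0$; and $S_B/(f)=Z_B$. Let $\omega$ be a non-zero element of $\pi_j\Fil^iT(Z)$, which lemma \ref{lemma_hochschild}(iii) identifies with $H^m(L\Omega^i_Z[-i]\otimes^L_Z\kappa)$. The maps
\[H^m(\Z_p(i)(Z_B))\longrightarrow H^m(L\Omega^i_Z[-i])\otimes B\longrightarrow H^m(L\Omega^i_Z[-i]\otimes^L_Z\kappa)\otimes B\]
are surjective, the first by theorem \ref{theorem_syntomic} and the second by (\ref{eq_bound}). So $\omega\otimes t$ lifts to $\pi_j\gr^iTC(Z_B;\Z_p)$.

We saw above that all $\N^a$ lie in $D^{\le m}$. Hence $\Z_p(a)(Z_B)\in D^{\le m+1}$, i.e., $\gr^aTC(Z_B;\Z_p)$ is $(2a-m-1)$-connective. By completeness, $\Fil^{i+1}TC(Z_B;\Z_p)$ is $(j+1)$-connective, so our class lifts further to $\pi_j\Fil^iTC(Z_B;\Z_p)$. By remark \ref{remark_BMS}(e) we have found an element of $TC_j(Z_B;\Z_p)$ whose image in $T_j(Z)\otimes B$ is $\omega\otimes t$.

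D.~Clausen, A.~Mathew and Morrow proved \cite[Thm.~C]{CMM} that if an $\F$-algebra has finite Krull dimension and all its residue fields satisfy $\rk_p\le m$, where $m\ge1$, then $K/p^r\to TC/p^r$ is an isomorphism on homotopy groups in degrees $\ge m$, for all $r$. This applies to $Z_B$, since $\Omega^1_{Z_B}$ is generated by $m$ elements. So our element comes from $K_j(Z_B;\Z_p)$. Let $x$ be its image in $K_j(R_B;\Z_p)$. Then $\tau(x)=\omega\otimes t$, and $\omega$ is non-zero in $T_j(R)$ by lemma \ref{lemma_hochschild}(i) and (iii).
\end{proof}

\subsection{The main theorem}\label{subsection_main}
We recall Vorst's localisation theorem \cite{Vorst}, in the generality of \cite[\S V.8]{Kbook}: if $NK_n(A)=0$, then $NK_n$ vanishes on every localisation of $A$.

\begin{proof}[Proof of theorem \ref{theorem_main}]
Suppose that $A$ is not regular. Let $\fp$ be minimal among the primes at which it is not regular, and put $R=A_\fp$. By the localisation theorem it suffices to show that $NK_n(R)\neq0$.

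The punctured spectrum of $R$ is regular, and $\pdim R\le\pdim A<n$. In particular the residue field of the excellent local ring $R$ is $F$-finite, so $R$ is $F$-finite by E.~Kunz \cite[Cor.~2.6]{Kunz}. We are therefore in the setting of section \ref{section_detecting}. By propositions \ref{proposition_criterion}, \ref{proposition_low} and \ref{proposition_high}, both $NK_j(R)$ and $NK_{j+1}(R)$ are non-zero whenever
\[\pdim R<j\le m\qquad\text{or}\qquad j\in\{m+2,m+4,\dots\}.\]
The first range includes $j=m$, by (\ref{eq_pdim}). So every integer $n>\pdim R$ is equal to $j$ or $j+1$ for some such $j$.
\end{proof}

\begin{remark}
Applying the theorem to the local rings of $A$, we see that for each $n>\pdim A$ the set $\{\fp:NK_n(A_\fp)\ne0\}$ is exactly the singular locus of $A$. The bound on $n$ cannot be lowered in dimensions zero and one, since $NK_0(\F[x]/(x^2))=0$ and $NK_1(\F[x,y]/(xy))=0$. We do not know whether $\pdim A$ can always be replaced by $\dim A$, nor whether the theorem has an analogue in mixed characteristic.
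\end{remark}

\section{The case of curves}\label{section_curves}
In this section $k$ is a perfect field, for the moment of any characteristic. We prove theorem \ref{theorem_curves} and then show that it fails over $\Q$. Both arguments need the following description of when $NK_1$ vanishes. The $K_1$-regular curves were determined by Vorst \cite{Vorst2}; we include a short proof of the form we require, using pro-excision as established in \cite{Morrow}.

\begin{lemma}\label{lemma_NK1}
Let $A$ be a reduced $k$-algebra of finite type and dimension $\le1$, with normalisation $\widetilde A$ and conductor $\mathfrak f$. Then the following are equivalent:
\begin{enumerate}
\item[(i)] $NK_1(A)=0$.
\item[(ii)] $\mathfrak f$ is a radical ideal of $\widetilde A$.
\item[(iii)] $A$ is $K_1$-regular.
\end{enumerate}
\end{lemma}
\begin{proof}
(i)$\Rightarrow$(ii): By the localisation theorem we may replace $A$ by its local ring at a singular point. Let $\fm$ be its maximal ideal and $\fM$ the Jacobson radical of $\widetilde A$; we must show that $\fM=\fm$. The ideals $\mathfrak f\subseteq\widetilde A$ and $\mathfrak f[t]\subseteq\widetilde A[t]$ are invertible, so \cite[Props.~1.4, 1.6]{Morrow} provide natural Mayer--Vietoris sequences of pro abelian groups for $A\to\widetilde A$ and for $A[t]\to\widetilde A[t]$. Since $\widetilde A$ is regular, they yield an exact sequence
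\[\{NK_2(A/\fm^r)\}_r\longrightarrow\{NK_2(\widetilde A/\fM^r)\}_r\longrightarrow NK_1(A)=0.\]
Thus, for $r\gg0$, the image of $NK_2(\widetilde A/\fM^r)$ in $NK_2(\widetilde A/\fM^2)$ is contained in the image of $NK_2(A/\fm^2)$.

Let $E$ be a finite-dimensional $k$-algebra with nilradical $J$. As $k$ is perfect, $\Omega^1_{E/k}\otimes_EE/J=J/J^2$. Applying $\operatorname{dlog}:K_2(E[t])\to\Omega^2_{E[t]/k}$, taking the coefficient of $dt$, and reducing modulo $t$ and $J$, we get a natural homomorphism $NK_2(E)\to J/J^2$. For $x\in J$ it sends the Dennis--Stein symbol $\langle x,t\rangle$ to $\pm x$. The previous paragraph therefore shows that $\fm/\fm^2\to\fM/\fM^2$ is surjective. Hence $\fM^a=\fm^a+\fM^{a+1}$ for all $a\ge1$, and so $\fM=\fm+\fM^a$ for all $a$. But $\fM^a\subseteq\fm$ for $a\gg0$.

(ii)$\Rightarrow$(iii): The rings $A/\mathfrak f$ and $\widetilde A/\mathfrak f$ are \'etale over $k$. Let $\underline t$ be a finite set of variables. By Geller and Weibel \cite{GW}, the map $K_1(A[\underline t],\mathfrak f[\underline t])\to K_1(\widetilde A[\underline t],\mathfrak f[\underline t])$ is surjective, with kernel a quotient of $(\mathfrak f/\mathfrak f^2\otimes_{\widetilde A}\Omega^1_{(\widetilde A/\mathfrak f)/(A/\mathfrak f)})[\underline t]=0$. Its target is independent of $\underline t$, because $\widetilde A$ and $\widetilde A/\mathfrak f$ are regular. Since $A/\mathfrak f$ is regular too, it follows that $K_1(A[\underline t])=K_1(A)$.

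(iii)$\Rightarrow$(i) is trivial.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem_curves}]
If $n\ge2$ then $A$ is regular by theorem \ref{theorem_main}.

If $n=1$ then $A$ is reduced, since a non-zero nilpotent $x$ would give a non-trivial unit $1+xt\in NK_1(A)$. So lemma \ref{lemma_NK1} applies.

If $n=0$ then we may assume that $A$ is reduced, as $K_0$ is nil-invariant. The hypothesis gives $\operatorname{Pic}A=\operatorname{Pic}A[t]$. By Traverso \cite{Traverso}, $A$ is then seminormal and its conductor is radical in $\widetilde A$. So $A$ is $K_1$-regular by the lemma, and hence $K_0$-regular by \cite[Cor.~2.1]{Vorst}.

If $n<0$ then every Noetherian ring of dimension $\le1$ is $K_n$-regular \cite[Thm.~B]{KSTblowup}.
\end{proof}

We finish by combining two known results to show that the characteristic hypothesis cannot be dropped.

\begin{example}\label{example_char_zero}
Gao \cite[Thm.~1.1]{Gao} constructs a one-dimensional domain $A$ of finite type over $\Q$ such that $\Omega^1_{A/\Q}$ is torsion-free. It has a unique singular point, which is rational and whose number of branches exceeds its embedding dimension.

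For a reduced curve over $\Q$, the calculation of Nil groups in \cite{CHWW1} specialises to
\[NK_2(A)\cong\ker\big(\Omega^1_{A/\Q}\to H^0_{\mathrm{cdh}}(A,\Omega^1)\big)\otimes_\Q t\Q[t].\]
This kernel consists of torsion forms, so $NK_2(A)=0$ although $A$ is singular. On the other hand, at the singular point we have $\dim_\Q\fM/\fM^2>\dim_\Q\fm/\fm^2$, so $\fM\neq\fm$ and $NK_1(A)\ne0$ by lemma \ref{lemma_NK1}. The fundamental theorem makes $NK_1(A)$ a direct summand of $NK_2(A[t^{\pm1}])$, and the localisation theorem then forces $NK_2(A[t])\neq0$. Therefore
\[K_2(A)=K_2(A[t])\neq K_2(A[t_1,t_2]),\]
and neither theorem \ref{theorem_main} nor theorem \ref{theorem_curves} holds over $\Q$.
\end{example}

\begin{thebibliography}{99}\small
\bibitem{Avramov} L.~Avramov, Infinite free resolutions, in \emph{Six lectures on commutative algebra}, Progr. Math. 166, Birkh\"auser, 1998, 1--118.
\bibitem{AVP} L.~Avramov and M.~Vigu\'e-Poirrier, Hochschild homology criteria for smoothness, \emph{Internat. Math. Res. Notices} (1992), 17--25.
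\bibitem{Bass} H.~Bass, Some problems in ``classical'' algebraic $K$-theory, in \emph{Algebraic $K$-theory II}, Lecture Notes in Math. 342, Springer, 1973, 3--73.
\bibitem{Bhatt} B.~Bhatt, Torsion completions are bounded, \emph{J. Pure Appl. Algebra} 223 (2019), 1940--1945.
\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, Topological Hochschild homology and integral $p$-adic Hodge theory, \emph{Publ. Math. IH\'ES} 129 (2019), 199--310.
\bibitem{CPT} T.~Chinburg, G.~Pappas and M.~J.~Taylor, The Nil $K$-groups of finite groups, with an appendix by M.~Morrow, arXiv:2609.13908.
\bibitem{CMM} D.~Clausen, A.~Mathew and M.~Morrow, $K$-theory and topological cyclic homology of henselian pairs, \emph{J. Amer. Math. Soc.} 34 (2021), 411--473.
\bibitem{CHWW1} G.~Corti\~nas, C.~Haesemeyer, M.~Walker and C.~Weibel, Bass' $NK$ groups and $cdh$-fibrant Hochschild homology, \emph{Invent. Math.} 181 (2010), 421--448.
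\bibitem{CHWW2} G.~Corti\~nas, C.~Haesemeyer, M.~Walker and C.~Weibel, A negative answer to a question of Bass, \emph{Proc. Amer. Math. Soc.} 139 (2011), 1187--1200.
\bibitem{CHW} G.~Corti\~nas, C.~Haesemeyer and C.~Weibel, $K$-regularity, $cdh$-fibrant Hochschild homology, and a conjecture of Vorst, \emph{J. Amer. Math. Soc.} 21 (2008), 547--561.
\bibitem{Gabber} O.~Gabber, Notes on some $t$-structures, in \emph{Geometric aspects of Dwork theory II}, de Gruyter, 2004, 711--734.
\bibitem{Gao} Y.~Gao, Counterexamples to Berger's conjecture and its Artinian analogue, arXiv:2612.33754.
\bibitem{GH} T.~Geisser and L.~Hesselholt, On a conjecture of Vorst, \emph{Math. Z.} 270 (2012), 445--452.
\bibitem{GL} T.~Geisser and M.~Levine, The $K$-theory of fields in characteristic $p$, \emph{Invent. Math.} 139 (2000), 459--493.
\bibitem{GW} S.~Geller and C.~Weibel, $K_1(A,B,I)$, \emph{J. Reine Angew. Math.} 342 (1983), 12--34.
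\bibitem{Gubeladze} J.~Gubeladze, On Bass' question for finitely generated algebras over large fields, arXiv:0803.1681.
\bibitem{HHW} C.~Haesemeyer and G.~Henderson-Walshe, $K_2$-regularity is equivalent to smoothness for toric varieties, arXiv:2608.27761.
\bibitem{KSTblowup} M.~Kerz, F.~Strunk and G.~Tamme, Algebraic $K$-theory and descent for blow-ups, \emph{Invent. Math.} 211 (2018), 523--577.
\bibitem{KST} M.~Kerz, F.~Strunk and G.~Tamme, Towards Vorst's conjecture in positive characteristic, \emph{Compos. Math.} 157 (2021), 1143--1171.
\bibitem{Kunz} E.~Kunz, On Noetherian rings of characteristic $p$, \emph{Amer. J. Math.} 98 (1976), 999--1013.
\bibitem{Morrow} M.~Morrow, $K$-theory of one-dimensional rings via pro-excision, \emph{J. Inst. Math. Jussieu} 13 (2014), 225--272; arXiv:1211.1533.
\bibitem{Shen} W.~Shen, On higher Du Bois singularities and $K$-regularity, preprint, 2025.
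\bibitem{TT} R.~Thomason and T.~Trobaugh, Higher algebraic $K$-theory of schemes and of derived categories, in \emph{The Grothendieck Festschrift III}, Progr. Math. 88, Birkh\"auser, 1990, 247--435.
\bibitem{Traverso} C.~Traverso, Seminormality and Picard group, \emph{Ann. Scuola Norm. Sup. Pisa} 24 (1970), 585--595.
\bibitem{Vorst} T.~Vorst, Localization of the $K$-theory of polynomial extensions, \emph{Math. Ann.} 244 (1979), 33--53.
\bibitem{Vorst2} T.~Vorst, Polynomial extensions and excision for $K_1$, \emph{Math. Ann.} 244 (1979), 193--204.
\bibitem{Weibel} C.~Weibel, Mayer--Vietoris sequences and module structures on $NK_*$, in \emph{Algebraic $K$-theory, Evanston 1980}, Lecture Notes in Math. 854, Springer, 1981, 466--493.
\bibitem{Kbook} C.~Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.
\end{thebibliography}
\end{document}
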